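# Mean dimension is not the minimum of metric mean dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge1$ we construct an explicit free $\mathbb Z^k$-action of mean dimension zero whose metric mean dimension is positive for every compatible metric. This disproves the dynamical Pontrjagin–Schnirelmann conjecture, already for homeomorphisms. The same example disproves the double variational principle for general systems, and the conjecture that systems of mean dimension zero are inverse limits of finite entropy systems. We also show that the Lindenstrauss–Weiss inequality is the only relation between mean dimension and the least metric mean dimension: every pair $0\le a\le b\le\infty$ occurs.

## 1. Introduction

A *system* is a continuous action $T$ of $\Gamma=\mathbb Z^k$ on a compact metrizable space $X$. Let $\mathcal D(X)$ be the set of compatible metrics. Lindenstrauss and Weiss [LW] proved that
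$$\operatorname{mdim}X\le\underline{\operatorname{mdim}}_M(X,\rho)\le\overline{\operatorname{mdim}}_M(X,\rho)\qquad(\rho\in\mathcal D(X)).$$

This inequality is the basic link between mean dimension and entropy. For example, Meyerovitch and Tsukamoto [MT] prove in two ways that a $\mathbb Z^k$-action commuting with an expansive $\mathbb Z^{k+1}$-action has finite mean dimension. One proof is topological. The other constructs a metric of finite metric mean dimension.

The following conjectures say that such topological and metric conclusions are always equivalent.

* **Conjecture I** ([GLT, §1.3], [LT, §1.4]). Every system has a metric $\rho$ with $\underline{\operatorname{mdim}}_M(X,\rho)=\operatorname{mdim}X$. This is the dynamical analogue of the Pontrjagin–Schnirelmann theorem.
* **Conjecture II** (double variational principle, [LT, §§1.1, 1.4]). Every system satisfies $\operatorname{mdim}X=\min_{\rho}\sup_\mu\operatorname{rdim}(X,\rho,\mu)$. Here $\mu$ ranges over invariant probability measures, and rdim is the upper or lower rate distortion dimension.
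* **Conjecture III** ([GLT, §1.3]). Every system of mean dimension zero is an inverse limit of systems of finite topological entropy.

Lindenstrauss and Tsukamoto call the first two "the central open problems" [LT, §1.4].

### Previous results

All three statements hold for systems with the *marker property*, which include free minimal systems and their extensions.

Conjectures I and III were proved in that setting by Lindenstrauss [L] for $k=1$, and by Gutman, Lindenstrauss and Tsukamoto [GLT] for all $k$. Conjecture II, and Conjecture I for upper metric mean dimension, were proved in that setting in [LT]; see [DV1] for $\mathbb Z^k$. A recent preprint [DV2] extends the double variational principle to systems whose mean dimension equals the dynamical dimension of [Me].

Free systems without the marker property were constructed by Tsukamoto, Tsutaya and Yoshinaga [TTY], by Shi [S], and by Dranishnikov and Levin [DL]. The last example has mean dimension zero, but it is isometric and so satisfies all three conjectures.

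### New results

We show that all three conjectures are false for every $k\ge1$, even for free actions. Write $\mathbb S^m$ for the unit sphere of $\mathbb R^{m+1}$.

**Theorem A.** *Let $k,m\ge1$ and $0<\delta<1$. There are nonempty closed shift-invariant sets $X\subset X^+\subset(\mathbb S^m)^{\Gamma}$ with the following properties.*

1. *The action on $X$ is free, and $\operatorname{mdim}X=\operatorname{mdim}X^+=0$.*
2. *For every $\rho\in\mathcal D(X)$ there is an invariant probability measure $\mu$ on $X$ such that*
$$\underline{\operatorname{mdim}}_M(X,\rho)\ \ge\ \underline{\operatorname{rdim}}(X,\rho,\mu)\ \ge\ m-\delta .$$
3. *For every $\rho\in\mathcal D(X^+)$, the mean Hausdorff dimension of $(X^+,\rho)$ is at least $m-\delta$.*

Parts (1) and (2) disprove Conjectures I and II. The bound is nearly the largest possible, since the whole shift $(\mathbb S^m)^\Gamma$ has metric mean dimension $m$ in its usual metric. Part (3) shows that Conjecture I cannot be repaired by using mean Hausdorff dimension. Unlike $X$, the system $X^+$ has periodic points.

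**Theorem B.** *For every $k\ge1$ and all $0\le a\le b\le\infty$, there is a free $\mathbb Z^k$-system $Y$ with*
$$\operatorname{mdim}Y=a,\qquad \min_{\rho\in\mathcal D(Y)}\underline{\operatorname{mdim}}_M(Y,\rho)=\min_{\rho\in\mathcal D(Y)}\overline{\operatorname{mdim}}_M(Y,\rho)=b .$$

**Corollary C.**

1. *The system $X$ is not an inverse limit of finite entropy systems. Thus Conjecture III is false.*
2. *There is a free $\mathbb Z^k$-system of mean dimension zero that does not embed in any $\mathbb Z^k$-system commuting with an expansive $\mathbb Z^{k+1}$-action.*

So the metric argument of [MT] gives a strictly stronger obstruction to expansiveness than finiteness of mean dimension.

### Method

Mean dimension zero can be forced by local constraints which every periodic configuration violates at only a small proportion of sites. On configurations of prime period $p$, a Vandermonde argument compresses all these constraints into at most $\delta p$ equations that are equivariant under $\mathbb Z/p$.

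We then prove a Borsuk–Ulam theorem for Riesz energy, whose constant does not depend on dimension. It shows that the solution set has large entropy at every scale, whichever metric is used.

The use of $\mathbb Z/p$-equivariant topology on periodic points goes back to [TTY]. The Vandermonde argument is Prony's classical method for sparse signals. Bounding homotopy dimension by a Hessian condition is the method of Andreotti–Frankel, Sha and Wu. The relevant property of Riesz kernels appears in work of Harvey and Lawson [HL].

## 2. Definitions

Logarithms are natural. Put $Q_N=\{0,\dots,N-1\}^k$ and $\rho_N(x,y)=\max_{u\in Q_N}\rho(T^ux,T^uy)$.

Let $\operatorname{Widim}_\varepsilon(X,\rho)$ be the least dimension of a finite polyhedron that receives a continuous map from $X$ with all fibres of diameter $<\varepsilon$. Let $\#(X,\rho,\varepsilon)$ be the least size of an open cover by sets of diameter $<\varepsilon$. Set
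$$\operatorname{mdim}X=\lim_{\varepsilon\to0}\lim_{N\to\infty}\frac{\operatorname{Widim}_\varepsilon(X,\rho_N)}{N^k},\qquad S(X,\rho,\varepsilon)=\lim_{N\to\infty}\frac{\log\#(X,\rho_N,\varepsilon)}{N^k}.$$
The lower and upper *metric mean dimensions* are the lower and upper limits of $S(X,\rho,\varepsilon)/\log(1/\varepsilon)$ as $\varepsilon\to0$.

For an invariant probability measure $\mu$, the *rate distortion function* $R(\rho,\mu,\varepsilon)$ is the infimum of the normalized mutual information $N^{-k}I(\xi;\eta)$. The infimum is over all $N\ge1$ and all random variables $\xi\in X$ and $\eta=(\eta_u)\in X^{Q_N}$ such that $\xi$ has law $\mu$ and
$$N^{-k}\sum_{u\in Q_N}\mathbb E\,\rho(T^u\xi,\eta_u)<\varepsilon. \tag{2.1}$$
The *rate distortion dimensions* are the lower and upper limits of $R(\rho,\mu,\varepsilon)/\log(1/\varepsilon)$. Choosing one point in each member of a cover shows that
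$$R(\rho,\mu,\varepsilon)\le S(X,\rho,\varepsilon).\tag{2.2}$$

Let $\dim_H(X,\rho,\varepsilon)$ be the supremum of those $s\ge0$ for which $\sum_i(\operatorname{diam}E_i)^s\ge1$ for every countable cover by sets $E_i$ of diameter $<\varepsilon$. The *mean Hausdorff dimension* is
$$\lim_{\varepsilon\to0}\liminf_{N\to\infty}N^{-k}\dim_H(X,\rho_N,\varepsilon).$$
Our lower bound applies a fortiori to the version with $\limsup$.

## 3. The systems

Put $r=m+1$. Write $x=(x_v)_{v\in\Gamma}$ with $x_v=(x_v^1,\dots,x_v^r)\in\mathbb R^r$, and let $(T^ux)_v=x_{u+v}$. Fix an integer $D\ge4r/\delta$. For $n\ge1$ set
$$d_n=2^nD,\qquad N_n=nd_n,\qquad M_n=N_n^k .$$

**Constraints forcing mean dimension zero.** Fix a bijection $\iota_n:Q_{N_n}\to\{0,\dots,M_n-1\}$. For $u\in Q_{N_n}$ let
$$U_{n,u}=\Big\{t\in\mathbb R:\ \frac{\iota_n(u)}{M_n}<nt-\lfloor nt\rfloor<\frac{\iota_n(u)+1}{M_n}\Big\}.$$
For fixed $n$ these sets are open and **pairwise disjoint**. For $x\in(\mathbb R^r)^\Gamma$ put
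$$c_n(x)=\#\{(u,i)\in Q_{N_n}\times\{1,\dots,r\}:\ x^i_u\in U_{n,u}\}.$$
This function is lower semicontinuous, so the following condition is closed:
$$c_n(T^vx)\le d_n\quad\text{for all }v\in\Gamma. \tag{$A_n$}$$

**Constraints forcing freeness.** Enumerate $\Gamma\setminus\{0\}$ as $\gamma_1,\gamma_2,\dots$. For $s\in\mathbb Z$ let
$$\psi_n(s)=\frac1{d_n}\Big(\frac{\sin(\pi s/d_n)}{\pi s/d_n}\Big)^2,\qquad \psi_n(0)=\frac1{d_n}.$$
These are the Fourier coefficients of a triangle function:
$$\sum_{s\in\mathbb Z}\psi_n(s)e^{2\pi is\theta}=\max\{0,\,1-d_n\operatorname{dist}(\theta,\mathbb Z)\}.\tag{3.1}$$
In particular $\sum_s\psi_n(s)=1$. The following condition is closed in $(\mathbb S^m)^\Gamma$:
$$\sum_{s\in\mathbb Z}\psi_n(s)\,x_{v+s\gamma_n}=0\quad\text{for all }v\in\Gamma. \tag{$B_n$}$$

Define
$$X^+=\{x\in(\mathbb S^m)^\Gamma:\ (A_n)\text{ holds for all }n\},\qquad X=\{x\in X^+:\ (B_n)\text{ holds for all }n\}.$$
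Both sets are closed and invariant. We show in §6 that they are nonempty.

**Proof of Theorem A(1).** If $x\in X$ and $T^{\gamma_n}x=x$, then $(B_n)$ gives $x_0=0$, which is impossible. So the action on $X$ is free.

Consider the staircase functions
$$g_{n,u}(t)=M_n\int_0^t\mathbf 1_{U_{n,u}} .$$
Each is continuous and nondecreasing, and fixes $\frac1n\mathbb Z$ pointwise. Hence $|g_{n,u}(t)-t|\le1/n$. Moreover $g_{n,u}(t)\in\frac1n\mathbb Z$ whenever $t\notin U_{n,u}$.

Fix $\rho\in\mathcal D(X^+)$ and $\varepsilon>0$. Choose integers $h,n_0$ such that $\rho(x,y)\le\varepsilon/2$ whenever $|x_v^i-y_v^i|\le2/n_0$ for all $v\in[-h,h]^k$ and all $i$. For $n\ge n_0$ and large $J$, define
$$G(x)=\big(g_{n,\,v\bmod N_n}(x_v^i)\big)_{v\in Q_{JN_n},\ 1\le i\le r}\qquad(x\in X^+).$$

The box $Q_{JN_n}$ is tiled by $J^k$ translates of $Q_{N_n}$. By $(A_n)$, at most $J^kd_n$ coordinates of $G(x)$ lie outside $\frac1n\mathbb Z$. Thus $G$ maps into the $J^kd_n$-skeleton of a finite cubical complex.

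If $G(x)=G(y)$, then $\rho(T^ux,T^uy)\le\varepsilon/2$ for all $u\in(h,\dots,h)+Q_{JN_n-2h}$. Composing $G$ with a shift, we obtain
$$\operatorname{Widim}_\varepsilon(X^+,\rho_{JN_n-2h})\le J^kd_n .$$
Letting $J\to\infty$ gives $\lim_N N^{-k}\operatorname{Widim}_\varepsilon(X^+,\rho_N)\le d_n/N_n^k\le1/n$. Since $n\ge n_0$ is arbitrary, $\operatorname{mdim}X^+=0$. Hence also $\operatorname{mdim}X=0$. ∎

## 4. A Borsuk–Ulam theorem for Riesz energy

Let $p$ be an odd prime. Call a finite-dimensional real orthogonal representation $V$ of $\mathbb Z/p$ *free* if it has no nonzero fixed vector. The action on its unit sphere $\mathbb S(V)$ is then free. Free representations have even dimension, and exist in every even dimension.

We use the Borsuk–Ulam theorem in the following form [D]: *if $V,W$ are free and there is a continuous equivariant map $\mathbb S(V)\to\mathbb S(W)$, then $\dim V\le\dim W$.*

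**Proposition 4.1.** *Let $V,W,E$ be free representations with*
$$q:=\dim V-\dim W-4>0 .$$
*Let $\Phi:\mathbb S(V)\to W$ be continuous and equivariant, and put $Z=\Phi^{-1}(0)$. Then $Z\ne\emptyset$. For every continuous equivariant $F:Z\to E$ with $\|F(x)\|\ge1$ for all $x$, there is an invariant probability measure $\nu$ on $Z$ such that*
$$\iint\|F(x)-F(y)\|^{-q}\,d\nu(x)\,d\nu(y)\le1 .$$

**Proof.** Put $w=q+2$, and let $W'$ be a free representation of dimension $w$.

*Step 1: there is no continuous equivariant map $Z\to\mathbb S(W')$.* Such a map would extend, by Tietze's theorem and averaging over the group, to an equivariant map $\Psi:\mathbb S(V)\to W'$. The map $(\Phi,\Psi)$ would vanish nowhere. Normalizing it would give an equivariant map $\mathbb S(V)\to\mathbb S(W\oplus W')$. This is impossible because $\dim(W\oplus W')=\dim V-2$. In particular $Z\neq\emptyset$.

*Step 2: an equilibrium measure.* For $\tau>0$ put
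$$K_\tau(z)=(\tau+\|z\|^2)^{-q/2},\qquad \mathcal I_\tau(\nu)=\iint K_\tau(F(x)-F(y))\,d\nu(x)\,d\nu(y) .$$
By compactness, some $\nu_\tau$ minimizes $\mathcal I_\tau$ among invariant probability measures on $Z$. Its potential
$$\phi(z)=\int K_\tau(z-F(y))\,d\nu_\tau(y)\qquad(z\in E)$$
is smooth and invariant, and tends to $0$ at infinity. Since $\|F\|\ge1$, we have $\phi(0)<1$.

Let $\lambda$ be the uniform measure on the orbit of a point $x\in Z$. The derivative of $\mathcal I_\tau((1-t)\nu_\tau+t\lambda)$ at $t=0$ equals $2(\phi(F(x))-\mathcal I_\tau(\nu_\tau))$. It is nonnegative by minimality. Hence
$$\phi\ge\mathcal I_\tau(\nu_\tau)\quad\text{on }F(Z).\tag{4.1}$$

*Step 3: a Hessian inequality.* Let $\Pi\subset E$ be a $w$-dimensional subspace, and let $z_\Pi$ be the orthogonal projection of $z$ to $\Pi$. Direct differentiation gives
$$\operatorname{tr}\big(\operatorname{Hess}K_\tau(z)|_\Pi\big)=q\,(\tau+\|z\|^2)^{-q/2-1}\Big((q+2)\frac{\|z_\Pi\|^2}{\tau+\|z\|^2}-w\Big)<0 .$$
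Integrating against $\nu_\tau$, we find that at every point the Hessian of $-\phi$ has positive trace on every $w$-plane.

*Step 4: $\mathcal I_\tau(\nu_\tau)\le1$.* Suppose not. By Sard's theorem, $\phi$ has a regular value $t$ with $1<t<\mathcal I_\tau(\nu_\tau)$. Then $M=\{\phi\ge t\}$ is a compact invariant manifold with boundary. It contains $F(Z)$ by (4.1), and it does not contain $0$.

So $\mathbb Z/p$ acts freely on $M$, and the quotient $\overline M$ is a compact flat Riemannian manifold with boundary. The function $-\phi$ descends to $\overline M$. It attains its maximum exactly on the boundary and has no critical point there.

Make a $C^2$-small perturbation, supported away from the boundary, to obtain a Morse function. By compactness, the strict trace inequality of Step 3 persists. The Hessian is therefore not negative definite on any $w$-plane, so every critical point has index at most $w-1$. By Morse theory [Mi, §§3, 6], $\overline M$ is homotopy equivalent to a finite CW complex of dimension at most $w-1$.

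Pull the principal $\mathbb Z/p$-bundle $M\to\overline M$ back to this complex. We obtain a free $\mathbb Z/p$-CW complex $P$ of dimension at most $w-1$ and an equivariant map $M\to P$. The sphere $\mathbb S(W')$ is $(w-2)$-connected, so an equivariant map $P\to\mathbb S(W')$ can be built one orbit of cells at a time. The composite
$$Z\xrightarrow{F}M\to P\to\mathbb S(W')$$
contradicts Step 1.

*Step 5: the limit.* Let $\nu$ be a weak* limit point of $\nu_\tau$ as $\tau\to0$. For $\tau<\tau'$ we have $\mathcal I_{\tau'}(\nu_\tau)\le\mathcal I_\tau(\nu_\tau)\le1$. Hence $\mathcal I_{\tau'}(\nu)\le1$ for every $\tau'>0$. Monotone convergence as $\tau'\to0$ finishes the proof. ∎

## 5. Periodic configurations

Let $p$ be an odd prime and $\chi:\Gamma\to\mathbb Z/p$ a homomorphism. Equip $(\mathbb R^r)^{\mathbb Z/p}$ with the cyclic shift $(\sigma x)_j=x_{j+1}$ and the Euclidean norm given by
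$$\|x\|^2=\frac1p\sum_j|x_j|^2 .$$
The subspace $V=\{x:\sum_jx_j=0\}$ is a free representation of dimension $r(p-1)$. For $x\in V$ put $\widetilde x=x\circ\chi\in(\mathbb R^r)^\Gamma$. Then $T^u\widetilde x=\widetilde{\sigma^{\chi(u)}x}$.

**Lemma 5.1.** *Let $n\ge0$, and suppose $\chi(\gamma_l)\ne0$ for $1\le l\le n$. There are a free representation $W$ and a continuous equivariant map $\Phi:\mathbb S(V)\to W$ such that*
$$\dim V-\dim W\ge(m-\delta)p-m,$$
*and such that, whenever $\Phi(x)=0$, the point $\widetilde x$ lies in $X^+$ and satisfies $(B_1),\dots,(B_n)$.*

**Proof.** The map $\Phi$ has three kinds of components.

*The alphabet.* Let $\Phi^0(x)=(|x_j|^2-1)_j$. Since $\|x\|=1$, this takes values in the sum-zero subspace of $\mathbb R^{\mathbb Z/p}$, which is free of dimension $p-1$. It vanishes exactly when every $x_j$ lies in $\mathbb S^m$.

*The conditions $(A_l)$, for all $l\ge1$.* The sets $U_{l,u}$ are disjoint as $u$ varies. So **every** $x\in V$ satisfies
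$$\sum_{j\in\mathbb Z/p}c_l(\widetilde{\sigma^jx})=\sum_{j,u,i}\mathbf 1_{U_{l,u}}(x^i_{j+\chi(u)})=\sum_{j,i}\sum_u\mathbf 1_{U_{l,u}}(x^i_j)\le rp.\tag{5.1}$$

Regard $\{c_l\le d_l\}$ as a nonempty closed subset of $(\mathbb R^r)^{Q_{N_l}}$. Let $b_j(x)$ be the Euclidean distance from $(x_{j+\chi(u)})_{u\in Q_{N_l}}$ to this set. Then $b_j$ is continuous and $b_j(\sigma x)=b_{j+1}(x)$. By (5.1), at most
$$e_l:=\lfloor rp/d_l\rfloor<p$$
of the numbers $b_j(x)$ are nonzero. With $\zeta=e^{2\pi i/p}$, define
$$\Phi^A_l(x)=\Big(\sum_jb_j(x)\zeta^{aj}\Big)_{1\le a\le e_l}\in\mathbb C^{e_l}.$$
Replacing $x$ by $\sigma x$ multiplies the $a$-th coordinate by $\zeta^{-a}\neq1$. So $\Phi^A_l$ is an equivariant map to a free representation of real dimension at most $2rp/d_l$.

Suppose $\Phi_l^A(x)=0$, and let $\Lambda=\{j:b_j(x)\ne0\}$. We have $|\Lambda|\le e_l$. If $\Lambda$ were nonempty, the Vandermonde matrix $(\zeta^{aj})_{1\le a\le|\Lambda|,\,j\in\Lambda}$ would be invertible and would annihilate the nonzero vector $(b_j(x))_{j\in\Lambda}$. Hence $\Lambda=\emptyset$, and $\widetilde x$ satisfies $(A_l)$.

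For large $l$ we have $e_l=0$, and $(A_l)$ holds automatically. So only finitely many of these components occur.

*The conditions $(B_l)$, for $l\le n$.* Let
$$\Phi_l^B=\sum_{s\in\mathbb Z}\psi_l(s)\,\sigma^{s\chi(\gamma_l)}:V\to V.$$
This map is linear and equivariant, and $\Phi^B_l(x)=0$ implies $(B_l)$ for $\widetilde x$. By (3.1), its eigenvalues are
$$\max\{0,\,1-d_l\operatorname{dist}(a\chi(\gamma_l)/p,\mathbb Z)\}\qquad(1\le a\le p-1),$$
each with multiplicity $r$. Since $\chi(\gamma_l)\ne0$, at most $2p/d_l$ values of $a$ give a nonzero eigenvalue. We take as target the image of $\Phi_l^B$, which is free of dimension at most $2rp/d_l$.

Let $\Phi$ be the direct sum of all these maps. Since $\sum_l1/d_l=1/D$,
$$\dim V-\dim W\ge r(p-1)-(p-1)-\frac{4rp}{D}\ge(m-\delta)p-m.\qquad∎$$

**Lemma 5.2.** *In the setting of Lemma 5.1, assume $(m-\delta)p>m+4$, and let $Z=\Phi^{-1}(0)$. Let $f:X^+\to\mathbb R^r$ be continuous with*
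$$|f(x)-2x_0|\le1\qquad(x\in X^+).\tag{5.2}$$
*Define $F:Z\to(\mathbb R^r)^{\mathbb Z/p}$ by $F(x)_j=f(\widetilde{\sigma^jx})$. Then there are an integer $q\ge(m-\delta)p-m-4$ and a $\sigma$-invariant probability measure $\nu$ on $Z$ with*
$$\iint\|F(x)-F(y)\|^{-q}\,d\nu(x)\,d\nu(y)\le1.\tag{5.3}$$

**Proof.** The map $F$ is equivariant, and $\|F(x)-2x\|\le1$. Let $F'$ be $F$ followed by orthogonal projection onto $V$. Since $x\in\mathbb S(V)$, we have $\|F'(x)-2x\|\le1$, and so $\|F'(x)\|\ge1$. Apply Proposition 4.1 to $F'$, and use $\|F(x)-F(y)\|\ge\|F'(x)-F'(y)\|$. ∎

Note that $F(x)_{\chi(u)}=f(T^u\widetilde x)$, and that the image of $\nu$ under $x\mapsto\widetilde x$ is $\Gamma$-invariant.

## 6. Lower bounds for every metric

For each $n$, choose a homomorphism $\Gamma\to\mathbb Z$ that vanishes on none of $\gamma_1,\dots,\gamma_n$. Reduce it modulo a sufficiently large prime $p_n$. This gives homomorphisms $\chi_n:\Gamma\to\mathbb Z/p_n$ to which Lemmas 5.1 and 5.2 apply, with $p_n\to\infty$. For fixed $N$, the map $\chi_n$ is injective on $Q_N$ once $n$ is large.

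The corresponding sets $Z$ are nonempty by Proposition 4.1. So for every $n$, some point of $X^+$ satisfies $(B_1),\dots,(B_n)$. By compactness, $X\ne\emptyset$.

### Proof of Theorem A(2)

Fix $\rho\in\mathcal D(X)$. Lipschitz functions are uniformly dense in $C(X)$. So there is a map $f:X\to\mathbb R^r$, Lipschitz for $\rho$ with some constant $L$, such that $|f(x)-2x_0|\le1$. Extend $f-2x_0$ to a continuous map from $X^+$ to the closed unit ball. This extends $f$ to $X^+$ so that (5.2) holds.

Apply Lemma 5.2 to $\chi_n$, obtaining $F_n$, $q_n$ and $\nu_n$. Let $\mu_n$ be the image of $\nu_n$ in $X^+$. Pass to a subsequence along which $\mu_n\to\mu$ weak*. The measure $\mu$ is invariant. It is supported on $X$, because each closed condition $(B_l)$ holds $\mu_n$-almost surely for $n\ge l$.

*Entropy at every scale.* Let $0<\varepsilon<1/\sqrt r$. Choose $\theta\in\mathbb R^r$ so that the faces of the cubical grid with vertex set $\theta+\varepsilon\mathbb Z^r$ are $f_*\mu$-null. Define
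$$\kappa(t)=\lfloor(t-\theta)/\varepsilon\rfloor\in\mathbb Z^r,$$
with the floor taken coordinatewise. Let $H_\lambda(N)$ denote the Shannon entropy of the finite-valued variable $(\kappa f(T^ux))_{u\in Q_N}$ when $x$ has law $\lambda$.

Let $x$ have law $\nu_n$, and put $\omega=(\kappa(F_n(x)_j))_{j\in\mathbb Z/p_n}$. If $x$ and $y$ give the same value of $\omega$, then $\|F_n(x)-F_n(y)\|\le\sqrt r\,\varepsilon$. By (5.3) and Markov's inequality,
$$\sum_z\mathbb P(\omega=z)^2\le(\sqrt r\,\varepsilon)^{q_n}.$$
Jensen's inequality then gives
$$H(\omega)\ge-\log\sum_z\mathbb P(\omega=z)^2\ge q_n\log\frac1{\sqrt r\,\varepsilon}.$$

We use Shearer's inequality [CGFS]: if a family of sets of coordinates covers every coordinate exactly $t$ times, then the sum of the marginal entropies is at least $t$ times the joint entropy.

Fix $N$, and take $n$ so large that $\chi_n$ is injective on $Q_N$. The $p_n$ translates of $\chi_n(Q_N)$ cover each element of $\mathbb Z/p_n$ exactly $N^k$ times. By invariance, each of the corresponding marginals of $\omega$ has entropy $H_{\mu_n}(N)$. Hence
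$$\frac{H_{\mu_n}(N)}{N^k}\ge\frac{H(\omega)}{p_n}\ge\frac{q_n}{p_n}\log\frac1{\sqrt r\,\varepsilon}.$$

The finite partition of $X^+$ defining $H_\mu(N)$ has $\mu$-null boundaries, so $H_{\mu_n}(N)\to H_\mu(N)$. Therefore
$$\frac{H_\mu(N)}{N^k}\ge(m-\delta)\log\frac1{\sqrt r\,\varepsilon}\qquad\text{for all }N\ge1.\tag{6.1}$$

*From entropy to rate distortion.* Let $\xi$ have law $\mu$, and let $\eta\in X^{Q_N}$ satisfy (2.1). Put $\alpha_u=\kappa f(T^u\xi)$ and $\beta_u=\kappa f(\eta_u)$. Then
$$\|\alpha_u-\beta_u\|_1\le r+\frac{rL}{\varepsilon}\,\rho(T^u\xi,\eta_u).$$

Every finite-valued random variable $\Delta\in\mathbb Z^r$ satisfies, by Gibbs' inequality,
$$H(\Delta)\le\mathbb E\|\Delta\|_1+\log\sum_{z\in\mathbb Z^r}e^{-\|z\|_1}\le\mathbb E\|\Delta\|_1+r .$$
Using the data processing inequality, we obtain
$$H_\mu(N)=I(\alpha;\beta)+H(\alpha\mid\beta)\le I(\xi;\eta)+\sum_{u\in Q_N}H(\alpha_u-\beta_u)\le I(\xi;\eta)+N^kr(L+2).$$

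Together with (6.1) and (2.2), this gives
$$S(X,\rho,\varepsilon)\ \ge\ R(\rho,\mu,\varepsilon)\ \ge\ (m-\delta)\log\frac1{\sqrt r\,\varepsilon}-r(L+2).$$
Neither $\mu$ nor $L$ depends on $\varepsilon$. Divide by $\log(1/\varepsilon)$ and let $\varepsilon\to0$. ∎

### Proof of Theorem A(3)

Fix $\rho\in\mathcal D(X^+)$. Choose an $L$-Lipschitz map $f$ satisfying (5.2), with $L\ge1$.

For large $N$, let $p$ be the largest prime not exceeding $N^k$. By the prime number theorem, $p/N^k\to1$. Put $\chi(u)=\sum_iu_iN^{i-1}\bmod p$, so that $\chi(Q_N)=\mathbb Z/p$.

Apply Lemma 5.2 with $n=0$. We have $\|F(x)-F(y)\|\le L\rho_N(\widetilde x,\widetilde y)$. So the image $\lambda$ of $\nu$ in $X^+$ satisfies $\iint\rho_N^{-q}\,d\lambda\,d\lambda\le L^q$. Consequently the set
$$\mathcal G=\Big\{x:\int\rho_N(x,y)^{-q}\,d\lambda(y)\le2L^q\Big\}$$
has measure at least $1/2$.

A closed set $E$ meeting $\mathcal G$ has $\lambda(E)\le2L^q(\operatorname{diam}E)^q$, where diameters refer to $\rho_N$. Taking closures does not change diameters. Hence every countable cover $(E_i)$ of $X^+$ satisfies
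$$\sum_i(\operatorname{diam}E_i)^q\ge\tfrac14L^{-q}.$$

Fix $0<t<1$ and $\varepsilon>0$ with $\varepsilon^{1-t}\le1/(4L)$. If all the $E_i$ have diameter $<\varepsilon$, then
$$\sum_i(\operatorname{diam}E_i)^{tq}\ge\tfrac14\,\varepsilon^{-(1-t)q}L^{-q}\ge1 .$$
Thus $\dim_H(X^+,\rho_N,\varepsilon)\ge tq\ge t((m-\delta)p-m-4)$. Divide by $N^k$ and let $N\to\infty$, then $\varepsilon\to0$, then $t\to1$. ∎

## 7. Proofs of Theorem B and Corollary C

### Proof of Theorem B

*Building blocks.* Let $O=\varprojlim\Gamma/2^l\Gamma$ be the dyadic odometer. It is free and zero-dimensional, and has an invariant metric. For $l\ge1$ put
$$a_l=\lfloor2^{lk}\min(a,l)\rfloor,\qquad m_l=\lfloor2^{lk}\min(b,l)\rfloor .$$
Let $X(m_l)$ be the system $X$ of Theorem A with $m=m_l$ and $\delta=1/2$, or the empty set if $m_l=0$. Set
$$K_l=\big(([0,1]^{a_l})^\Gamma\times O\big)\ \sqcup\ X(m_l).$$
This system is free and has mean dimension $a_l$. By Theorem A, its lower metric mean dimension is at least $m_l-1$ for every compatible metric.

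On a full shift over a compact metric alphabet $(A,d)$, the metric $\sup_v2^{-|v|}d(x_v,y_v)$ has entropy at scale $\varepsilon$ at most $\log\#(A,d,\varepsilon)$. Both alphabets used in $K_l$ have covering numbers at most $\max\{1,(C_l/\varepsilon)^{m_l}\}$ for some constant $C_l$. The odometer contributes no entropy. After rescaling, we obtain $\rho^l\in\mathcal D(K_l)$ with
$$\operatorname{diam}(K_l,\rho^l)\le2^{-l-1},\qquad S(K_l,\rho^l,\varepsilon)\le m_l\log(1/\varepsilon)\quad(0<\varepsilon<1).\tag{7.1}$$

*Gluing.* Let $O^+=O\sqcup\bigsqcup_{l\ge1}\Gamma/2^l\Gamma$. Represent a point of $O$ by its sequence of residues. Represent $v\in\Gamma/2^l\Gamma$ by the sequence
$$(v\bmod2,\ \dots,\ v\bmod2^l,\ *,\ *,\ \dots).$$
Put two sequences at distance $2^{-j}$ if they first differ in position $j$. This makes $O^+$ a compact space with an isometric action. Each point of $\Gamma/2^l\Gamma$ is at distance at least $2^{-l-1}$ from all other points.

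Form $Y$ by replacing each point of $\Gamma/2^l\Gamma$ with a copy of $(K_l,\rho^l)$. Points lying over different points of $O^+$ keep their distance in $O^+$. By (7.1), this defines a compact metric space $(Y,\rho)$.

Let $Y_l=Q_{2^l}\times K_l$ be the clopen part lying over $\Gamma/2^l\Gamma$. Define the action on it by
$$T^u(v,x)=(v',T^zx),\qquad\text{where } u+v=v'+2^lz,\quad v'\in Q_{2^l}.$$
Together with the action on $O$, this is a free action on $Y$. It is continuous because the diameters of the inserted copies tend to $0$.

*Computation.* On each copy $\{v\}\times K_l$ we have $\rho^l_N\le\rho_{2^lN}\le\rho^l_{N+1}$. Hence
$$\operatorname{mdim}Y_l=2^{-lk}a_l,\qquad S(Y_l,\rho,\varepsilon)=2^{-lk}S(K_l,\rho^l,\varepsilon).$$

Given $\varepsilon\in(0,1)$, choose $l_0$ with $2^{-l_0}<\varepsilon$. Residues modulo $2^{l_0}$ partition $Y\setminus(Y_1\cup\dots\cup Y_{l_0})$ into finitely many clopen sets, each of $\rho_N$-diameter $<\varepsilon$ for all $N$. So this part contributes neither width nor entropy at scale $\varepsilon$. It follows that
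$$\operatorname{mdim}Y=\sup_l2^{-lk}a_l=a,\qquad S(Y,\rho,\varepsilon)=\max_{l\le l_0}S(Y_l,\rho,\varepsilon)\le b\log(1/\varepsilon).$$
In particular $\overline{\operatorname{mdim}}_M(Y,\rho)\le b$.

Finally, let $\rho'\in\mathcal D(Y)$ be arbitrary. The subgroup $2^l\Gamma$ preserves $\{0\}\times K_l$ and acts there as the system $K_l$. Therefore
$$\underline{\operatorname{mdim}}_M(Y,\rho')\ge2^{-lk}\,\underline{\operatorname{mdim}}_M\big(K_l,\rho'|_{\{0\}\times K_l}\big)\ge2^{-lk}(m_l-1).$$
The right side tends to $b$ as $l\to\infty$. ∎

### Proof of Corollary C

(1) An inverse limit of finite entropy systems has a metric of zero metric mean dimension (compare [BS, Proposition A.1]). Indeed, suppose $X=\varprojlim X_i$, with projections $\varpi_i$ and metrics $\rho^i$ of diameter at most $1$. Choose $t_i\downarrow0$ with
$$\log(1/t_i)\ge i\sum_{j\le i}h_{\rm top}(X_j),$$
and set $\rho(x,y)=\sup_it_i\rho^i(\varpi_ix,\varpi_iy)$. For $t_{i+1}<\varepsilon\le t_i$,
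$$S(X,\rho,\varepsilon)\le\sum_{j\le i}h_{\rm top}(X_j)\le\frac1i\log\frac1\varepsilon .$$
So $\overline{\operatorname{mdim}}_M(X,\rho)=0$, contradicting Theorem A(2).

(2) By [MT, §4.2], a $\mathbb Z^k$-system commuting with an expansive $\mathbb Z^{k+1}$-action has a compatible metric of finite upper metric mean dimension. The same is then true of all its subsystems. Apply Theorem B with $a=0$ and $b=\infty$. ∎
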